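# KAZHDAN CONSTANTS OF ELEMENTARY GROUPS OVER FINITELY GENERATED RINGS

Claude

*Autonomous unpublished manuscript*

**Abstract.** The elementary group $EL_n(R)$ and the Steinberg group $St_n(R)$ over an associative ring $R$ with generators $1,x_1,\dots,x_d$ are considered. The spectral gap of the Laplace operator of these groups is calculated up to a term bounded in $n$. It is expressed by means of the one-sided ideals generated by subsets of the generators. The Kazhdan constant of the universal lattices is found to be $\sqrt{2/(n+2d)}\,(1+O(n^{-1/2}))$, uniformly in $d$, for commuting and for noncommuting variables. For polynomial rings and free algebras over $\mathbf F_p$ the number $2d$ is replaced by $pd/(p-1)$. Representations which attain these asymptotics are constructed.

## 1. Introduction

By universal lattices we mean the groups $EL_n(R)$, $n\ge3$, where $R$ is the polynomial ring $\mathbf Z[x_1,\dots,x_d]$ or the free ring $\mathbf Z\langle x_1,\dots,x_d\rangle$. Every elementary group over a finitely generated ring is a quotient of one of them. Their standard generators are the elementary matrices with an entry $\pm1$ or $\pm x_l$. We denote by $\kappa$ the Kazhdan constant with respect to these generators.

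Property (T) for $SL_n(\mathbf Z)$ was proved by Kazhdan [1], and the problem of calculating $\kappa$ goes back to Serre (see [2]). The first estimates are due to Burger [3] and Shalom [4]. Kassabov [5] proved that $\kappa\ge(42\sqrt n+860)^{-1}$, whereas an example of Żuk, given in [4], shows that $\kappa\le\sqrt{2/n}$. The lower bound was improved with the help of a computer by Kaluba, Kielak and Nowak [6] (see also [7]).

For polynomial rings, property (T) was established by Shalom [8] and Vaserstein [9]. Relative Kazhdan constants over noncommutative rings were estimated by Kassabov [10]. Ershov and Jaikin-Zapirain [11] proved property (T) for $EL_n(R)$ and $St_n(R)$ over every finitely generated ring, with
$$\kappa\ge\bigl(8(12\sqrt{2d+2n}+36\sqrt2)\bigr)^{-1}.$$
Another proof for large $n$ was given recently in [12]. As far as we know, the asymptotic value of $\kappa$ has not been determined in the literature, nor has the way in which it depends on the ring.

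The purpose of this paper is to find this value. For the universal lattices we prove that
$$\kappa^2=\frac{2+O(n^{-1/2})}{n+2d},$$
with an absolute constant in the error term (Theorem 2). No relation between $d$ and $n$ is assumed. For an arbitrary finitely generated ring we prove that the spectral gap equals $2c(n-1)+O(1)$, where $c$ is an explicit invariant of the ring and its generators (Theorem 1).

The two terms of $n+2d$ have different origins. The first comes from vectors which are sums of $n$ vectors, each fixed by a copy of $EL_{n-1}(R)$. The second comes from vectors fixed by the whole subgroup $SL_n(\mathbf Z)$, and has no counterpart over $\mathbf Z$. The known proofs of property (T) pass through a relative property (T) or through a sum of squares in a fixed rank, and a constant factor is lost at this step. We instead estimate the Laplace operator on each of the two kinds of vectors, and then bound its off-diagonal blocks.

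Several of our tools are known. Spectral measures of abelian subgroups are used as in [3–5], and the counting of disjoint translates in Lemma 1 is a variant of an argument in [5]. Angles between spaces of invariant vectors appear in [13] and [11]. Lemma 2 is a finite rank version of the multiplicativity phenomenon for infinite dimensional groups [14]. Induction on the rank by deleting one index was used for the Kac walk in [15, 16] and for property (T) in [6].

## 2. The groups $St_n(R)$ and $EL_n(R)$

Let $R\ne0$ be an associative ring with unit, generated by $x_0=1,x_1,\dots,x_d$. The group $St_n(R)$, $n\ge3$, is generated by the elements $e_{ij}(a)$, $i\ne j$, $a\in R$, with the relations
$$e_{ij}(a)e_{ij}(b)=e_{ij}(a+b),$$
$$[e_{ij}(a),e_{kl}(b)]=1\quad(j\ne k,\ i\ne l),\qquad [e_{ij}(a),e_{jl}(b)]=e_{il}(ab)\quad(i\ne l).\tag{1}$$
The group $EL_n(R)$ is its image in $GL_n(R)$. Both groups are generated by the elements $e_{ij}(x_l)$. We denote either of them by $G$.

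All representations are unitary. We call a representation *reduced* if it has no nonzero $G$-invariant vector. The Kazhdan constant is
$$\kappa(G)=\inf_v\max_{i,j,l}\|e_{ij}(x_l)v-v\|,$$
where $v$ runs over the unit vectors of all reduced representations. Put
$$\Delta_l=\sum_{i\ne j}\bigl(2-e_{ij}(x_l)-e_{ij}(-x_l)\bigr),\qquad\text{so that}\qquad(\Delta_lv,v)=\sum_{i\ne j}\|e_{ij}(x_l)v-v\|^2.\tag{2}$$
For positive weights $w=(w_0,\dots,w_d)$ let $\Delta_w=\sum w_l\Delta_l$. The *spectral gap* $\lambda(G,w)$ is the infimum of $(\Delta_wv,v)$ over the same vectors $v$. We shall use the theorem of [11] that $St_n(R)$ has property (T) for $n\ge3$, that is, $\lambda(St_n(R),w)>0$.

Lower bounds will be proved for $St_n(R)$ and upper bounds for $EL_n(R)$, so that both hold for both groups.

We call a set $A\subset\{0,\dots,d\}$ *deficient* if the elements $x_l$, $l\in A$, generate a proper left ideal or a proper right ideal of $R$. Define
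$$c=c(R,w)=\min\Bigl\{\sum_{l\notin A}w_l:\ A\text{ is deficient}\Bigr\}.\tag{3}$$
The empty set is deficient and no deficient set contains $0$. Hence $w_0\le c\le\sum w_l$.

Let $p$ be the least prime dividing the characteristic of $R$, with $p=2$ in characteristic zero. We put
$$\beta=p/(p-1).$$

We need the following subgroups. Write $[n]=\{1,\dots,n\}$ and $\hat\jmath=[n]\setminus\{j\}$.

- For disjoint $I,J\subset[n]$ and an additive subgroup $\mathfrak a\subset R$, let $U(I,J;\mathfrak a)$ be the abelian group generated by $e_{ij}(a)$, $i\in I$, $j\in J$, $a\in\mathfrak a$. The orthogonal projection onto its invariant vectors is denoted by $E(I,J;\mathfrak a)$.
- For a subring $S\ni1$, let $G_S(I)$ be generated by $e_{ik}(a)$, $i,k\in I$, $a\in S$. For $S=\mathbf Z\cdot1$ we write $\Lambda(I)$.

An element which normalizes a subgroup commutes with the projection onto its invariant vectors. The map $e_{ij}(a)\mapsto e_{ji}(-a)$ is an isomorphism $St_n(R)\to St_n(R^{\rm op})$. Therefore every assertion about columns and left ideals has an analogue for rows and right ideals. We use these analogues without separate formulation.

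The letter $C$ denotes positive constants. The symbol $\tau$ denotes any quantity whose modulus is at most $C\theta^n$, with $\theta<1$. These constants never depend on the representation. They are absolute, except in Proposition 1 and in section 5, where they may depend on $R$, its generators and $w$. In the proofs we may assume that $n$ is large.

## 3. Invariant vectors of abelian subgroups

**Lemma 1.** *Let $|I|\ge2$, let $\xi$ be fixed by $\Lambda(I)$, and put $E=E(I,J;\mathfrak a)$. Then*

(a) *$\|E(I',J;\mathfrak a)\xi-E\xi\|^2\le2^{1-|I'|}\|\xi-E\xi\|^2$ for every $I'\subset I$;*

(b) *$\|\xi-E(\{i\},J;\mathfrak a)\xi\|^2\ge\beta^{-1}\|\xi-E\xi\|^2$ for every $i\in I$.*

*Proof.* Let $I=\{1,\dots,m\}$ and let $N$ be the compact group dual to $\mathfrak a^J$. The group $U(I,J;\mathfrak a)$ is a quotient of $(\mathfrak a^J)^m$. Hence the vector $\xi-E\xi$ has a spectral measure $\nu$ on $N^m\setminus\{0\}$, of total mass $|\nu|=\|\xi-E\xi\|^2$. By (1), $\nu$ is invariant under the transformations $\chi_u\mapsto\chi_u\pm\chi_t$, $u\ne t$. Put
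$$S_t=\{\chi:\ \chi_1=\dots=\chi_{t-1}=0,\ \chi_t\ne0\}.$$

Add $\chi_t$ to an arbitrary subset of the first $t-1$ coordinates. This gives $2^{t-1}$ disjoint translates of $S_t$, so that $\nu(S_t)\le2^{1-t}|\nu|$. We may take $I'=\{1,\dots,k\}$. The left hand side of (a) is then $\sum_{t>k}\nu(S_t)\le2^{1-k}|\nu|$.

For (b) take $i=1$. Every nonzero element of $N$ has order at least $p$. Hence the images of the sets $S_t$, $t\ge2$, under the maps $\chi_1\mapsto\chi_1+a\chi_t$, $1\le a\le p-1$, are pairwise disjoint. They lie in $\{\chi_1\ne0\}$. Thus $(p-1)\,\nu\{\chi_1=0\}\le\nu\{\chi_1\ne0\}$, which is (b). ∎

**Lemma 2.** *Let $S\ni1$ be a subring of $R$, let $r\in R$, and put $E=E(\hat\jmath,\{j\};Sr)$. Then $E$ commutes with $G_S(\hat\jmath)$. If $\xi,\eta$ are fixed by $G_S(\hat\jmath)$ and $E\xi=0$, then for distinct $k,l\in\hat\jmath$*
$$|(e_{kj}(r)\xi,\eta)|\le2^{3-n}\|\xi\|\|\eta\|,\qquad|(e_{kj}(r)\xi,e_{lj}(r)\eta)|\le2^{3-n}\|\xi\|\|\eta\|.\tag{4}$$

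*Proof.* The first assertion follows from (1). Since $E$ also commutes with all $e_{kj}(r)$, we may replace $\eta$ by $\eta-E\eta$.

Conjugation by $\prod_{l\ne j,k}e_{lk}(a_l)$, $a_l\in S$, transforms $e_{kj}(r)$ into $e_{kj}(r)\prod e_{lj}(a_lr)$. Therefore
$$(e_{kj}(r)\xi,\eta)=(e_{kj}(r)u\xi,\eta)\qquad\text{for all }u\in U(\hat\jmath\setminus\{k\},\{j\};Sr).\tag{5}$$
Let $F$ be the projection onto the invariants of this last group. The vector $F\xi$ lies in the closed convex hull of the vectors $u\xi$. Hence (5) equals $(e_{kj}(r)F\xi,F\eta)$. By Lemma 1(a), $\|F\xi\|^2\le2^{3-n}\|\xi\|^2$, and the same holds for $\eta$. This gives the first inequality. The second follows from (5) with $u=e_{lj}(-r)$. ∎

**Lemma 3.** *Let $B,D$ be orthogonal projections whose ranges have zero intersection. If*
$$\|(1-D)B\xi\|\le\varepsilon\|(1-B)\xi\|\qquad\text{for all }\xi\in\operatorname{Im}D,$$
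*then $\|BD\|\le\varepsilon$.*

*Proof.* For the operator $T=DBD$ on $\operatorname{Im}D$ the hypothesis reads $T-T^2\le\varepsilon^2(1-T)$. Hence the spectrum of $T$ lies in $[0,\varepsilon^2]\cup\{1\}$. If $\varepsilon<1$ and $1$ belongs to the spectrum, then it is an eigenvalue, and its eigenvectors belong to both ranges. This is excluded, and so $\|BD\|^2=\|T\|\le\varepsilon^2$. ∎

## 4. Vectors fixed by a subgroup of rank $n-1$

In this section we fix a reduced representation. Let $P_j$ be the projection onto the invariants of $G_R(\hat\jmath)$. For a left ideal $\mathfrak l$ and a right ideal $\mathfrak r$ put
$$K_j(\mathfrak l)=E(\hat\jmath,\{j\};\mathfrak l),\qquad L_j(\mathfrak r)=E(\{j\},\hat\jmath;\mathfrak r).$$
These projections commute with $P_j$. We write $K_j=K_j(R)$ and $L_j=L_j(R)$.

**Lemma 4.** *We have $\|K_jL_jP_j\|=\tau$, and $\|P_iP_j\|=\tau$ for $i\ne j$.*

*Proof.* Let $\xi\in\operatorname{Im}P_j$ and $L_j\xi=\xi$. Fix $k\ne j$ and put $I=[n]\setminus\{j,k\}$. The vector $\xi$ is fixed by $U(I,\{k\};R)$, and so
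$$E(I,\{j\};R)\xi=E(I,\{j,k\};R)\xi.$$
The elements $e_{jk}(b)$ normalize $U(I,\{j,k\};R)$ and fix $\xi$. Hence they fix this vector. By Lemma 1(a), its distance from $K_j\xi$ is at most $2^{(3-n)/2}\|(1-K_j)\xi\|$.

Now apply the row version of Lemma 1(b) to $K_j\xi$, which is fixed by $\Lambda(\hat\jmath)$. Since $\beta\le2$, we obtain
$$\|(1-L_j)K_j\xi\|^2\le2\,\|(1-E(\{j\},\{k\};R))K_j\xi\|^2\le2^{4-n}\|(1-K_j)\xi\|^2.$$
A vector fixed by $P_j$, $K_j$ and $L_j$ is $G$-invariant, hence zero. Lemma 3, applied in $\operatorname{Im}P_j$, gives the first assertion.

Let $\xi\in\operatorname{Im}P_i$ and $\eta\in\operatorname{Im}P_j$ be unit vectors, and put $I=[n]\setminus\{i,j\}$. The vector $\eta$ is fixed by $U(I,\{i\};R)$ and by $U(\{i\},I;R)$. Using Lemma 1(a) twice, we find
$$(\xi,\eta)=(K_i\xi,\eta)+\tau=(L_iK_i\xi,\eta)+\tau=\tau.\qquad∎$$

Define an operator on $\operatorname{Im}P_j$ by
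$$h_j=2\sum_lw_l\bigl(2-K_j(Rx_l)-L_j(x_lR)\bigr).$$

**Lemma 5.** *We have $h_j\ge2c(1-\tau)$.*

*Proof.* The projections $K_j(Rx_l)$ commute with one another and with $K_j$. Consider their common eigenspace on which exactly those with $l\in A$ equal $1$. If $\sum_{l\notin A}w_l<c$, then $\sum_{l\in A}Rx_l=R$, and $K_j=1$ on this eigenspace. Therefore
$$\sum_lw_l\bigl(1-K_j(Rx_l)\bigr)\ge c(1-K_j).$$
The same argument applies to the rows, and so $h_j\ge2c(2-K_j-L_j)$. On $\operatorname{Im}P_j$ we have $K_j+L_j\le1+\|K_jL_jP_j\|$. It remains to use Lemma 4. ∎

**Proposition 1.** *Let $v$ be a unit vector such that $\Delta_wv=\lambda v$, and let $s=\sum_i\|P_iv\|^2$. Then $s\le1+\tau$ and*
$$s\Bigl(2c-\frac\lambda{n-1}\Bigr)\le C\sqrt{\frac{(1-s)_+}n}+\tau,\tag{6}$$
*where $t_+=\max(t,0)$.*

*Proof.* Put $\xi_i=P_iv$ and $y=\sum\xi_i$. Then $(v,y)=s$. By Lemma 4, $\|y\|^2=s+\tau$, and hence
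$$\|v-y\|^2=1-s+\tau.\tag{7}$$
This proves the first assertion.

Only the generators involving the index $i$ move $\xi_i$. For $r=\pm x_l$ we have
$$e_{ki}(r)\xi_i=K_i(Rr)\xi_i+z_{ik},\qquad z_{ik}=e_{ki}(r)\bigl(1-K_i(Rr)\bigr)\xi_i,$$
and there is a similar formula for $e_{ik}(r)\xi_i$. Summation gives
$$\Delta_wy=(n-1)\sum_ih_i\xi_i-\sum w_l\,\zeta.\tag{8}$$
In the last sum there are four vectors $\zeta=\sum_{i\ne k}z_{ik}$ for every $l$. They correspond to the two signs of $r$ and to the choice of columns or rows. We fix one of them, of column type, and show that
$$(\zeta,y)=\tau,\qquad\|\zeta\|^2\le2(n-1)s+\tau.\tag{9}$$

Let $j\ne i$ and $F=E([n]\setminus\{i,j\},\{i\};R)$. This projection commutes with $e_{ki}(r)$ and $K_i(Rr)$. By Lemma 1(a), $\|F\xi_i-K_i\xi_i\|=\tau$. Since $(1-K_i(Rr))K_i=0$, it follows that $\|Fz_{ik}\|=\tau$.

The projection $F$ fixes $\xi_j$. It also fixes $z_{jm}$ for $m\ne i$, because the elements $e_{ti}(a)$, $t\ne i,j$, belong to $G_R(\hat\jmath)$ and commute with $e_{mj}(r)$. Thus, for $j\ne i$,
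$$(z_{ik},\xi_j)=\tau,\qquad(z_{ik},z_{jm})=\tau\quad\text{if }m\ne i.$$
By symmetry, the last relation also holds if $k\ne j$. For $j=i$, Lemma 2 with $S=R$ gives $(z_{ik},\xi_i)=\tau$, and $(z_{ik},z_{im})=\tau$ for $m\ne k$.

So $(\zeta,y)=\tau$, and $(z_{ik},z_{jm})=\tau$ unless $(j,m)$ equals $(i,k)$ or $(k,i)$. Since $\|z_{ik}\|\le\|\xi_i\|$, we obtain (9).

By (7) and (9),
$$|(v,\zeta)|\le\|v-y\|\,\|\zeta\|+\tau\le C\sqrt{n(1-s)_+}+\tau.$$
Take the scalar product of (8) with $v$. On the left we get $\lambda s$. On the right, $(h_i\xi_i,v)=(h_i\xi_i,\xi_i)$, since $h_i\xi_i\in\operatorname{Im}P_i$. Lemma 5 now gives
$$\lambda s\ge2c(n-1)s-C\sqrt{n(1-s)_+}-|\tau|,$$
which is (6). ∎

## 5. The spectral gap

**Theorem 1.** *Let $R\ne0$ be a ring with generators $1,x_1,\dots,x_d$, let $w$ be positive weights, and let $c$ be given by (3). Then for $G=St_n(R)$ and for $G=EL_n(R)$*
$$\lambda(G,w)=2c(n-1)+O(1),\qquad n\to\infty.$$

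*Proof.* We begin with the upper bound. Let the minimum in (3) be attained at $A$. Suppose that $\mathfrak l=\sum_{l\in A}Rx_l\ne R$; for a right ideal one uses rows in the same way. The group $EL_n(R)$ permutes the set $(R/\mathfrak l)^n$. Let $\delta$ be the delta function at the point $(1,0,\dots,0)$.

This point is moved only by generators $e_{k1}(\pm x_l)$ with $l\notin A$. Hence $(\Delta_w\delta,\delta)\le2c(n-1)$. Its orbit contains all nonzero columns of zeros and ones, so the invariant component of $\delta$ has squared norm at most $1/(2^n-1)$. Subtracting this component, we get
$$\lambda(G,w)\le2c(n-1)+\tau.\tag{10}$$

For the lower bound put
$$\lambda_n=\lambda(St_n(R),w),\qquad\ell_n=\frac{\lambda_n}{n-1},\qquad\delta_n=2c-\ell_n.$$
The number $\lambda_n>0$ belongs to the spectrum of $\Delta_w$ in the full group $C^*$-algebra. Evaluation at this point of the spectrum extends to a state. The corresponding representation contains a unit vector $v$ with $\Delta_wv=\lambda_nv$. This vector is orthogonal to the invariant vectors, so we may assume that the representation is reduced. Let $s$ be as in Proposition 1, and put $\eta=(1-s)_+$.

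Let $\Delta^{(i)}$ be the part of $\Delta_w$ formed by the generators which do not involve the index $i$. Then $\sum_i\Delta^{(i)}=(n-2)\Delta_w$. Moreover, $\Delta^{(i)}\ge\lambda_{n-1}(1-P_i)$, since $G_R([n]\setminus\{i\})$ is a quotient of $St_{n-1}(R)$. Therefore $(n-2)\lambda_n\ge\lambda_{n-1}(n-s)$. Since $s\le1+\tau$, this gives
$$\ell_n\ge\ell_{n-1}\Bigl(1+\frac{1-s}{n-1}\Bigr)\ge\ell_{n-1}\Bigl(1+\frac\eta n-|\tau|\Bigr).\tag{11}$$
All $\ell_n$ are positive and the errors in (11) are summable. Hence $\inf\ell_n>0$. By (10), the $\ell_n$ are also bounded from above.

Suppose that $\delta_n>0$. If $s\le1/2$, then $\eta\ge1/2$. If $s>1/2$, then (6) gives $\delta_n^2\le C\eta/n+|\tau|$. Substituting into (11), we find a constant $a>0$ such that, for large $n$,
$$\delta_n\le\delta_{n-1}-a\min(1/n,\delta_n^2)+n^{-2}\qquad\text{whenever }\delta_n>0.\tag{12}$$

Since $\sum1/n$ diverges, (12) shows that $\liminf\delta_n\le0$. Choose $N$ such that (12) holds for $n>N$, $\delta_N\le a/2$, and the number $M=aN/2$ is at least $\max(2,2/a)$. We prove by induction that $\delta_n\le M/n$ for all $n\ge N$.

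This is true for $n=N$. Suppose that it is true for $n-1$ and that $\delta_n>M/n$. By the choice of $M$ we have $a\min(1/n,\delta_n^2)\ge2M/n^2$. Then (12) gives
$$\delta_n\le\frac M{n-1}-\frac{2M-1}{n^2}\le\frac Mn,$$
a contradiction. Thus $\lambda_n\ge2c(n-1)-M$ for $n\ge N$. ∎

Let us list some values of $c$ when all weights equal $1$.

- For $\mathbf Z$, for polynomial rings and for free rings with their standard generators, $c=1$.
- For the Weyl algebra $\mathbf Z\langle x,y\rangle/(xy-yx-1)$ with the generators $1,x,y$, we have $c=2$.
- If all the generators are invertible, for example in a group ring, then $c=d+1$.

The bounded term in Theorem 1 depends on the ring. To obtain estimates uniform in $d$, we shall use the theorem only for $R=\mathbf Z$, in the following form.

**Corollary 1.** *In any representation of $St_n(R)$, let $Q$ be the projection onto the invariants of $\Lambda([n])$. Then, with an absolute constant $C$,*
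$$\Delta_0\ge(2n-C)(1-Q).\tag{13}$$

*Proof.* The group $\Lambda([n])$ is a quotient of $St_n(\mathbf Z)$. ∎

## 6. Vectors fixed by the integer subgroup

We again fix a reduced representation. All constants are now absolute. Let $\mathfrak a$ be the additive subgroup of $R$ spanned by $x_1,\dots,x_d$. Put $E_j=E(\hat\jmath,\{j\};\mathfrak a)$, and let $Q_j$ be the projection onto the invariants of $\Lambda(\hat\jmath)$. Then $Q_j$ commutes with $E_j$, and $Q_jQ=Q$.

**Lemma 6.** *If $Q\xi=\xi$, then $\|(1-E_j)\xi\|^2\ge(\beta^{-1}-|\tau|)\|\xi\|^2$.*

*Proof.* Divide $[n]$ into two sets $I$ and $J$, each with at least $(n-1)/2$ elements, so that $j\in J$. Put $B=E(I,J;\mathfrak a)$. We have $E_j\le E(I,\{j\};\mathfrak a)$. By Lemma 1(b), applied to the action of $\Lambda(J)$,
$$\|(1-E_j)\xi\|^2\ge\beta^{-1}\|(1-B)\xi\|^2.$$
Thus it is enough to prove that $\|BQ\|=\tau$.

Given $i\ne k$, put $I'=I\setminus\{i,k\}$, $J'=J\setminus\{i,k\}$ and $B'=E(I',J';\mathfrak a)$. Apply Lemma 1(a) first to pass from $(I,J)$ to $(I',J)$, and then to pass from $(I',J)$ to $(I',J')$. We obtain
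$$\|B'\xi-B\xi\|\le|\tau|\,\|(1-B)\xi\|.$$
The element $e_{ik}(1)$ commutes with $B'$, and so it fixes $B'\xi$. Hence it moves $B\xi$ by at most $|\tau|\,\|(1-B)\xi\|$. Summing over $i,k$ and using (2) and (13), we get
$$\|(1-Q)B\xi\|\le|\tau|\,\|(1-B)\xi\|.$$

By (1), the groups $\Lambda([n])$ and $U(I,J;\mathfrak a)$ generate $G$. So the ranges of $B$ and $Q$ have zero intersection, and Lemma 3 completes the proof. ∎

The next lemma is the step at which the dependence on $d$ disappears.

**Lemma 7.** *Let $X_{jl}=\sum_{k\ne j}\bigl(2-e_{kj}(x_l)-e_{kj}(-x_l)\bigr)$. Then*
$$\sum_{l=1}^dX_{jl}\ge2n\,Q_j(1-E_j)-C\sqrt n.$$

*Proof.* The projections $E_{jl}=E(\hat\jmath,\{j\};\mathbf Zx_l)$ commute with one another, with $Q_j$, and with all the operators $X_{jm}$. Their product over $1\le l\le d$ is $E_j$. Put
$$F_l=E_{j1}\cdots E_{j,l-1}(1-E_{jl}).$$
These projections are mutually orthogonal, and their sum is $1-E_j$. Since $X_{jl}\ge F_lX_{jl}$, it suffices to prove that $X_{jl}\ge2nQ_j-C\sqrt n$ on $\operatorname{Im}F_l$.

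Write $X_{jl}=2(n-1)-Z$. Let $u\in\operatorname{Im}F_l$, and put $u_0=Q_ju$, $u_1=u-u_0$. Then $E_{jl}u_0=0$. Lemma 2 with $S=\mathbf Z\cdot1$ and $r=\pm x_l$ gives
$$|(Zu_0,u_0)|\le|\tau|\,\|u_0\|^2,\qquad\|Zu_0\|\le C\sqrt n\,\|u_0\|.$$
Since $(X_{jl}u_1,u_1)\ge0$, we have
$$(X_{jl}u,u)\ge(2n-2-|\tau|)\|u_0\|^2-2\|Zu_0\|\,\|u_1\|\ge2n\|u_0\|^2-C\sqrt n\,\|u\|^2.\qquad∎$$

**Proposition 2.** *There is an absolute constant $C$ such that, in every reduced representation of $St_n(R)$,*
$$\Delta_0+\frac\beta n\sum_{l=1}^d\Delta_l\ge2n-C\sqrt n.\tag{14}$$

*Proof.* Consider the positive operator
$$Y=\frac1n\sum_jQ_j(1-E_j).$$
Since $\Delta_l=\sum_jX_{jl}$, Lemma 7 gives
$$\frac\beta n\sum_{l=1}^d\Delta_l\ge2\beta n\,Y-C\sqrt n.\tag{15}$$

Let $\xi\in\operatorname{Im}Q$. Then $Y\xi$ is the mean of the $n$ vectors $(1-E_j)\xi$. By Lemma 6,
$$(Y\xi,\xi)\ge(\beta^{-1}-|\tau|)\|\xi\|^2.$$
The element $e_{ik}(1)$ fixes $(1-E_j)\xi$ for $j\ne i,k$. Therefore it moves $Y\xi$ by at most $4\|\xi\|/n$, and $(\Delta_0Y\xi,Y\xi)\le16\|\xi\|^2$. By (13), $\|(1-Q)YQ\|\le C/\sqrt n$.

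Since $(1-Q)Y(1-Q)\ge0$, these two estimates show that
$$Y\ge\beta^{-1}Q-C/\sqrt n.$$
Hence the left hand side of (15) is at least $2nQ-C\sqrt n$. Adding (13), we obtain (14). ∎

## 7. Kazhdan constants

**Theorem 2.** *There is an absolute constant $C$ with the following properties. Let $n\ge3$ and $d\ge0$, and let $G$ be $St_n(R)$ or $EL_n(R)$.*

(a) *For every ring $R\ne0$ with generators $1,x_1,\dots,x_d$,*
$$\frac{2-Cn^{-1/2}}{n+\beta d}\le\kappa(G)^2\le\frac{2+Cn2^{-n}}n.$$

(b) *If $R$ is the polynomial ring or the free associative algebra in $x_1,\dots,x_d$ over $\mathbf Z$ or over $\mathbf Z/m$, $m\ge2$, then*
$$\frac{2-Cn^{-1/2}}{n+\beta d}\le\kappa(G)^2\le\frac{2+Cn2^{-n}}{n+\beta d}.$$
*Here $\beta=2$ over $\mathbf Z$, and $\beta=p/(p-1)$ over $\mathbf Z/m$, where $p$ is the least prime divisor of $m$.*

*Proof.* Suppose that every generator moves a unit vector $v$ of a reduced representation by at most $\varepsilon$. By (2) and (14),
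$$2n-C\sqrt n\le n(n-1)(1+\beta d/n)\,\varepsilon^2.$$
This gives the lower bound in (a) and (b).

For the upper bound in (a) we use Żuk's vector $n^{-1/2}\sum_i\delta_{\epsilon_i}\in\ell^2(R^n)$, where the $\epsilon_i$ are the standard basis columns. Every generator moves it by at most $\sqrt{2/n}$. The orbit of $\epsilon_1$ contains all the $\epsilon_i$ and has at least $2^n-1$ points. So the invariant component has squared norm at most $n/(2^n-1)$. Subtracting it and normalizing, we get the required bound.

For (b) we construct unit vectors $v_0,\dots,v_d$ in $d+1$ reduced representations of $EL_n(R)$. The vector $v_l$ will be fixed by all $e_{ij}(x_k)$ with $k\ne l$. We denote the number $\|e_{ij}(x_l)v_l-v_l\|^2$ by $D_l$; it will not depend on $i,j$.

To define $v_0$, map $R$ onto $\mathbf F_p$ by sending $x_1,\dots,x_d$ to zero, and take the vector just constructed in $\ell^2(\mathbf F_p^n)$. Then
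$$D_0=\frac2n\Bigl(1-\frac n{p^n-1}\Bigr)^{-1}.$$

For $l\ge1$, map $R$ onto $\mathbf F_p[t]/(t^2)$ by sending $x_l$ to $t$ and the other variables to zero. The group acts transitively on the set $\mathcal O$ of columns over this ring which are nonzero modulo $t$. This set has $p^n(p^n-1)$ elements. Let $f\in\ell^2(\mathcal O)$ be the normalized characteristic function of the subset $\mathbf F_p^n\setminus\{0\}$.

The function $f$ is fixed by all $e_{ij}(x_k)$ with $k\ne l$, including $k=0$. Its invariant component has squared norm $p^{-n}$. The element $e_{ij}(x_l)$ takes the $p^n-p^{n-1}$ columns with nonzero $j$-th entry out of the support of $f$, and fixes the other columns of the support. Subtracting the invariant component and normalizing, we obtain a vector $v_l$ with
$$D_l=\frac2\beta\,(1-p^{-n})^{-2}.$$

In the direct sum of these representations take the unit vector
$$v=\sqrt\gamma\,\sum_{l=0}^dD_l^{-1/2}v_l,\qquad\gamma=\Bigl(\sum_{l=0}^dD_l^{-1}\Bigr)^{-1}.$$
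Every generator moves $v$ by exactly $\sqrt\gamma$. Finally,
$$\gamma^{-1}=\frac n2\Bigl(1-\frac n{p^n-1}\Bigr)+\frac{\beta d}2\,(1-p^{-n})^2,$$
so that $\gamma\le(2+Cn2^{-n})/(n+\beta d)$. ∎

**Corollary 2.** *For the universal lattices, $\kappa\sim\sqrt{2/(n+2d)}$ as $n\to\infty$, uniformly in $d$. For arbitrary nonzero rings with $d=o(n)$ generators, $\kappa\sim\sqrt{2/n}$.*

Thus, for a fixed ring, the leading term of the Kazhdan constant does not depend on the ring, whereas that of the spectral gap does, through the invariant (3). When $d$ is comparable with $n$ or larger, Theorem 2(b) shows that the Kazhdan constant also depends on the characteristic. In both regimes commuting and noncommuting variables give the same leading term.

The proof of Proposition 2 uses property (T) only for $St_n(\mathbf Z)$. It therefore gives another proof of property (T) for $St_n(R)$ when $n$ exceeds an absolute constant.

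Our results are asymptotic in $n$. They do not improve the bound of [11] for small $n$, and we do not claim that the error $O(n^{-1/2})$ in Theorem 2 is the best possible.
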